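\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cQ}{\mathcal{Q}}

\begin{document}

\title[Uniqueness and blowup for the wave equation]{Uniqueness and blowup for the stochastic wave equation and its second order SDE model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gomez, Lee, Mueller, Neuman and Salins proved uniqueness, nonuniqueness and blowup theorems for $\ddot X=|X|^\alpha\dot B$, which they proposed as a model for the wave equation $\partial_t^2u=\partial_x^2u+|u|^\alpha\dot W$ with white noise. We prove all three for the wave equation itself. Pathwise uniqueness holds for $\alpha\ge1/2$ if the initial position has no zeros. Uniqueness fails for zero data whenever $0<\alpha<1$. For $\alpha>1$, nonzero data with integrable first derivatives lead to blowup almost surely. The last two results are sharp on a logarithmic scale. We also settle pathwise uniqueness for the SDE for every exponent and every initial point.
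\end{abstract}
\maketitle

\section{Introduction and Main Results}

A differential equation with Lipschitz coefficients has a unique global solution. How far noise allows this condition to be relaxed depends on the equation. For the scalar SDE $dX=f(X)dB$, H\"older continuity of index $1/2$ gives pathwise uniqueness \cite{YW}. For the heat equation with noise term $|u|^\alpha\dot W$, pathwise uniqueness holds for $\alpha>3/4$ \cite{MP} and at $\alpha=3/4$ \cite{LXY}, and it fails for $\alpha<3/4$ \cite{MMP}. The critical exponent for blowup of that equation is $3/2$ \cite{M00}.

We study these questions for the wave equation
\begin{equation}\label{swe}
\partial_t^2u=\partial_x^2u+f(u)\dot W,\qquad u(0,\cdot)=u_0,\quad \partial_tu(0,\cdot)=u_1,
\end{equation}
where $x\in\R$, $\dot W$ is space-time white noise, $u_0\in C^1(\R)$ and $u_1\in C(\R)$. As a first step towards \eqref{swe}, Gomez, Lee, Mueller, Neuman and Salins \cite{GLMNS} considered
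\begin{equation}\label{sde}
dX=Y\,dt,\qquad dY=|X|^\alpha dB,\qquad (X_0,Y_0)=(x_0,y_0).
\end{equation}
For $(x_0,y_0)\ne(0,0)$ they proved pathwise uniqueness when $\alpha>1/2$ and almost sure blowup when $\alpha>1$. They also proved nonuniqueness from the origin when $0<\alpha<1$. Mueller, Neuman, Salins and Truong \cite{MNST} improved the first result: if $\alpha>-1/2$ and $(x_0,y_0)\neq(0,0)$, there is a pathwise unique strong solution up to blowup, and it never reaches the origin. They described analogous results for \eqref{swe} as out of reach.

For the wave equation on an interval, Han \cite{Han} proved uniqueness in law for uniformly nondegenerate coefficients of H\"older index above $3/4$. Mueller \cite{M97} excluded blowup when $f$ grows at most like $u(\log u)^{1/2-\eps}$; see also \cite{MS}. Mueller and Richards \cite{MR} asked whether multiplicative noise can cause blowup. Divergence of second moments is treated in \cite{Chow}, and blowup caused by a drift in \cite{FN}. The preprint \cite{Deng}, which we do not use, states blowup with positive probability for superlinear powers under conditions on the initial data.

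For $z=(t,x)$ let $\cC(z)=\{(s,y):s\geq0,\ |y-x|\le t-s\}$, and put $D_t=\cC(t,0)$. Let $w$ solve \eqref{swe} with $f=0$. A solution of \eqref{swe} is a continuous random field, adapted to a filtration in which $W$ is a white noise, such that
\[
u(z)=w(z)+\frac12\int_{\cC(z)}f(u)\,dW .
\]
Our first result carries the main theorem of \cite{GLMNS} over to \eqref{swe}, and includes the endpoint.

\begin{theorem}\label{t1}
Let $f(u)=|u|^\alpha$ with $1/2\le\alpha<1$, and suppose that $u_0$ has no zeros. Then \eqref{swe} has a strong solution, and pathwise uniqueness holds.
\end{theorem}

In the next two theorems $f(u)=F(|u|)$, where $F$ is continuous and nondecreasing, $F(0)=0$, and for some $\kappa\ge1$,
\begin{equation}\label{doubling}
0<F(2r)\le2^\kappa F(r)\qquad(r>0).
\end{equation}
We set $\ell(r)=r/F(r)$ and $\ell_n=\ell(2^n)$ for $n\in\mathbf Z$.

\begin{theorem}\label{t2}
Suppose that $F$ is Lipschitz on $[\eps,\infty)$ for every $\eps>0$, and that $\sum_{n\le0}\ell_n^\theta<\infty$ for some $\theta\in(0,1)$. If $u_0=u_1=0$, then \eqref{swe} has a solution such that, almost surely, $u\not\equiv0$ on $D_t$ for every $t>0$. Hence pathwise uniqueness and uniqueness in law both fail. This applies to $F(r)=r^\alpha$ for every $0<\alpha<1$.
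\end{theorem}

Now let $F$ be locally Lipschitz on $[0,\infty)$. Let $u^N$ be the solution with coefficient $F(|u|\wedge N)$, and put
\[
\sigma_N=\inf\Big\{t:\sup_{D_t}|u^N|\ge N\Big\},\qquad \sigma=\lim_{N\to\infty}\sigma_N .
\]
The $u^N$ are consistent and define the solution $u$ on $D_t$ for $t<\sigma$. If $\sigma<\infty$, then $\sup_{D_t}|u|\to\infty$ as $t\uparrow\sigma$.

\begin{theorem}\label{t3}
Suppose that $F$ is locally Lipschitz on $[0,\infty)$, and that $\sum_{n\ge0}\ell_n^\theta<\infty$ for some $\theta\in(0,1)$. If $u_0',u_1\in L^1(\R)$ and $(u_0,u_1)\not\equiv(0,0)$, then $\sigma<\infty$ almost surely. This applies to $F(r)=r^\alpha$ for every $\alpha>1$.
\end{theorem}

Finally we return to \eqref{sde}. For $\alpha<0$ we put $|0|^\alpha=\infty$, and we always require $\int|X|^{2\alpha}dt$ to be locally finite.

\begin{theorem}\label{t4}
Let $-1/2<\alpha\le1/2$, $\alpha\ne0$, and $(x_0,y_0)=(0,0)$. Then \eqref{sde} has nonzero solutions, but none of them is strong. Consequently, among all $\alpha\in\R$ and all initial points, pathwise uniqueness for \eqref{sde} fails exactly when
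\[
(x_0,y_0)=(0,0)\quad\text{and}\quad\alpha\in(-1/2,0)\cup(0,1).
\]
\end{theorem}

\noindent\textbf{Remarks:}
\begin{enumerate}
\item For $p>1$, Theorem \ref{t2} covers $F(r)=r\log^p(1/r)$ near zero, and Theorem \ref{t3} covers $F(r)=r\log^pr$ near infinity. Both conclusions are false for $p=1$; see Proposition \ref{p-sharp}.
\item Theorems \ref{t1}--\ref{t3} use the classical martingale property along characteristics \cite{CW,Walsh}. The use of local times to prove pathwise uniqueness is familiar from scalar SDE \cite{LG}. The main new step is Proposition \ref{p-double}.
\item The time change in the proof of Theorem \ref{t4} is from \cite{GLMNS,MNST}. The use of entropy is suggested by work on Lyapunov exponents \cite{Bax,BBP}.
\item We do not prove that $1/2$ is optimal in Theorem \ref{t1}, although we expect this. We also do not decide here whether \eqref{sde} has a nonzero strong solution from the origin when $1/2<\alpha<1$.
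\end{enumerate}

\noindent\textbf{Structure of the paper.} Sections \ref{s1}--\ref{s4} prove Theorems \ref{t1}--\ref{t4} in order. Section \ref{s4} can be read independently. Constants $c,C$ may change from line to line.

\section{Proof of Theorem \ref{t1}}\label{s1}

We first collect some facts about the solution $u$ of \eqref{swe} with a Lipschitz coefficient $g$ in place of $f$. It is obtained by Picard iteration \cite{Walsh}, so $u(z)$ depends only on the noise in $\cC(z)$. The Burkholder--Davis--Gundy (BDG) inequality, Gronwall's lemma and Kolmogorov's criterion give
\begin{equation}\label{holder}
E\|u\|^p_{C^{1/4}(D_L)}\le C\qquad(p,L<\infty),
\end{equation}
where $C$ depends on $g$ only through $\sup_r|g(r)|/(1+|r|)$.

We use the null coordinates $a=t+x$, $b=t-x$, and from now on $u(a,b)$ and $\cC(a,b)$ refer to them. Thus
\[
\cC(a,b)=\{(a',b'):a'\le a,\ b'\le b,\ a'+b'\ge0\},
\]
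and $D_t$ has vertex $a=b=t$. Squares will have sides parallel to these axes. Define
\[
\mu(da\,db)=\tfrac18g(u)^2\,da\,db,\qquad q(a,b)=\tfrac18\int_{-a}^bg(u(a,b'))^2\,db' .
\]
Note that $q$ is nondecreasing in $b$.

For fixed $b$, the process $M_a=u(a,b)-w(a,b)$, $a\ge-b$, is a continuous martingale in the filtration of the noise in $\{a'\le a\}$, and
\begin{equation}\label{qv}
\langle M\rangle_a=\mu(\cC(a,b))=\int_{-b}^aq(a',b)\,da' .
\end{equation}
To see this, approximate $g(u)$ on each small square by its value at the lowest vertex, or by an initial value if the square meets $t=0$. These integrands are predictable both in $t$ and in $a$.

Let $\phi\ge0$ be bounded and integrable. Apply It\^o's formula to a function $\Phi$ with $\Phi''=\phi$ and $0\le\Phi'\le\|\phi\|_1$. For stopping times $a_1\le a_2$ we get
\begin{equation}\label{occ}
\frac12\int_{a_1}^{a_2}\phi(u)\,q\,da\le\|\phi\|_1\big(|M_{a_2}-M_{a_1}|+|N_{a_2}-N_{a_1}|+2V\big).
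\end{equation}
Here $N=\|\phi\|_1^{-1}\int\Phi'(u)dM$ satisfies $d\langle N\rangle\le d\langle M\rangle$, and $V$ is the variation of $w(\cdot,b)$ on $[a_1,a_2]$. The same statements hold with $a$ and $b$ exchanged.

Now assume the hypotheses of Theorem \ref{t1} and fix $D=D_L$. For $\eps<1/e$ let $u^\eps$ be the solution with coefficient $f_\eps(r)=(|r|\vee\eps)^\alpha$, and put
\[
\lambda=\log(1/\eps),\qquad K=(|u^\eps|\vee\eps)^{\alpha-1},\qquad \nu(da\,db)=\1_DK^2\,da\,db .
\]

\begin{lemma}\label{l-frost}
There is a tight family of random variables $\Gamma_\eps$ such that $\nu(Q)\le\Gamma_\eps\lambda h^{7/5}$ for every square $Q$ of side $h\le1$.
\end{lemma}

\begin{proof}
Let $\phi(r)=(|r|\vee\eps)^{-1}\1_{\{|r|\le1\}}$. Then $\|\phi\|_1\le4\lambda$, and $K^2\le1+\phi(u^\eps)$ because $\alpha\ge1/2$. By \eqref{holder} and BDG, the $L^k(P)$ norm of the right side of \eqref{occ} is at most $C_k\lambda h^{1/2}$ on an interval of length $h$. Integrating in $b$ gives
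\[
\Big\|\int_{Q\cap D}\phi(u^\eps)\,q\,da\,db\Big\|_k\le C_k\lambda h^{3/2}.
\]
Take $k=30$ and sum over dyadic squares. Since $\sum_j4^j2^{-jk/10}<\infty$, the asserted bound holds for the measure $\1_D\phi(u^\eps)q\,da\,db$.

It remains to remove the factor $q$. Let $2c=\min_{[-L,L]}|u_0|>0$. By \eqref{holder} there are random times $t_\eps>0$, with $1/t_\eps$ tight, such that $|u^\eps|\ge c$ on $D\cap\{t\le t_\eps\}$. In this layer $K^2\le c^{2\alpha-2}$. At any later point of $D$, the segment defining $q$ crosses the layer, so $q\ge c^{2\alpha}t_\eps/4$.
\end{proof}

Let $v$ be either an arbitrary solution of \eqref{swe} driven by $W$, or $u^{\eps'}$ with $\eps'<\eps$. Then
\[
\xi:=u^\eps-v=\frac12\int_{\cC(\cdot)}G\,dW,\qquad |G|\le K|\xi|+\eps^\alpha,
\]
because $|r^\alpha-s^\alpha|\le r^{\alpha-1}|r-s|$ for $r>0$ and $s\ge0$.

Fix $R$. Let $S$ be the first time $t$ at which either $|\xi|$ reaches $1$ in $D\cap\{s\le t\}$, or
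\[
\sup_Q\ h^{-7/5}\nu(Q\cap\{s\le t\})\ge R\lambda ,
\]
the supremum being over squares of side $h\le1$. Put $S=L$ if this does not happen. Define $\bar\xi$ like $\xi$, with the bounded integrand $G\1_{\{s\le S\}}$, so that $\bar\xi=\xi$ up to time $S$. Set
\[
\beta=\lambda^{4/5},\qquad \Xi=\sup_De^{-\beta t}|\bar\xi| .
\]
All moments of $\Xi$ are finite.

Let $z,z'\in D$ have null coordinates differing by at most $h\le1/\beta$, and let $t$ be the time coordinate of $z$. The set $\cC(z)\triangle\cC(z')$ lies in two null strips of width $2h$. Covering them by squares of side $h$ gives
\begin{align*}
\int_{\cC(z)\triangle\cC(z')}e^{-2\beta(t-s)}\1_{\{s\le S\}}\,d\nu
&\le CR\lambda h^{7/5}\sum_{j\ge0}e^{-\beta hj}\\
&\le CR\lambda^{-3/25}(\beta h)^{2/5}.
\end{align*}
Covering $\cC(z)$ by squares of side $1/\beta$ bounds the integral over the whole cone by $CR\lambda^{-3/25}$. Therefore BDG gives, with $p=40$ and $m=\lambda^{-3/50}\|\Xi\|_p+\eps^\alpha$,
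\[
e^{-\beta t}\|\bar\xi(z)\|_p\le Cm,\qquad e^{-\beta t}\|\bar\xi(z)-\bar\xi(z')\|_p\le C(\beta h)^{1/5}m .
\]
Apply Kolmogorov's criterion on each of the $O(\beta^2)$ squares of side $1/\beta$ covering $D$. This yields
\[
\|\Xi\|_p\le C\beta^{2/p}m=C\lambda^{-1/50}\|\Xi\|_p+C\lambda^{1/25}\eps^\alpha .
\]
For small $\eps$ the first term can be absorbed. Since $\beta=o(\lambda)$,
\[
\Big\|\sup_D|\bar\xi|\Big\|_p\le Ce^{\beta L}\lambda^{1/25}\eps^\alpha\longrightarrow0 .
\]
If $\Gamma_\eps<R$ and $\sup_D|\bar\xi|<1$, then $\xi=\bar\xi$ on $D$. By Lemma \ref{l-frost}, it follows that $\sup_D|u^\eps-v|\to0$ in probability, uniformly in the choice of $v$.

Taking $v=u^{\eps'}$ shows that $u^\eps$ converges locally uniformly in probability. The limit is a strong solution, and every other solution driven by $W$ coincides with it. \qed

\section{Proof of Theorem \ref{t2}}\label{s2}

We follow the nondecreasing process
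\[
\cA(t)=\mu(D_t),
\]
which is the quadratic variation accumulated in $D_t$. The next proposition says that it passes from $U^2$ to $4U^2$ in a time not much longer than $\ell(U)$. The mass already present cannot be concentrated in both null directions at once. So one of the two outgoing waves is wide, and that wave generates new mass.

\begin{proposition}\label{p-double}
Let $\theta\in(0,1)$ and $\gamma\ge0$. There is $C_0=C_0(\kappa,\theta,\gamma)$ with the following property. Let $U,L>0$, and let $u$ be the solution with a Lipschitz coefficient $g$ satisfying
\[
F(|r|\wedge U)\le g(r)\le F(|r|\vee U).
\]
Suppose that $|w|$ and the variation of $w$ along every null line are at most $\gamma U$. Put $\ell=\ell(U)$ and $T=C_0L(\ell/L)^\theta$. Then
\begin{equation}\label{fail}
P\big(\exists\,t\in[0,L-T]:\ \cA(t)=U^2,\ \cA(t+T)\le4U^2\big)\le C_0\ell/L .
\end{equation}
\end{proposition}

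\begin{proof}
Let $\Lambda=(L/\ell)^{(1-\theta)/(3\kappa)}$, so that $T=C_0\ell\Lambda^{3\kappa}$. We may assume that $\Lambda$ exceeds a large constant depending on $\gamma$, since otherwise \eqref{fail} is trivial for large $C_0$. In particular $\ell\le L$ and $\ell\le T$. By \eqref{doubling},
\begin{equation}\label{Fbounds}
F(\Lambda U)\le(2\Lambda)^\kappa F(U),\qquad F(U/\Lambda)\ge(2\Lambda)^{-\kappa}F(U).
\end{equation}
The constants $c,C$ below do not depend on $C_0$.

\emph{Step 1: a likely event.} Call $z\in D_L$ \emph{tame} if $\mu(\cC(z))\le4U^2$. Call $b\in[0,L]$ \emph{bad} if
\[
\int_{-b}^L\1_{\{(a,b)\text{ tame},\ |u(a,b)|\le U/\Lambda\}}\,q(a,b)\,da>U^2/4,
\]
and \emph{good} otherwise. Define bad and good values of $a$ symmetrically.

Fix $b$. Apply \eqref{occ} with $\phi=\1_{[-U/\Lambda,U/\Lambda]}$, from $a=-b$ until $a=L$ or $\langle M\rangle$ exceeds $4U^2$. If $b$ is bad, then
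\[
|M|+|N|>(\Lambda/16-2\gamma)U
\]
at the terminal time. Both martingales have quadratic variation at most $4U^2$. The exponential martingale inequality therefore gives
\[
P(b\text{ is bad})\le Ce^{-c\Lambda^2}.
\]
By \eqref{qv}, the same inequality gives
\[
P(z\text{ tame},\ |u(z)|>yU)\le2e^{-cy^2}\qquad(y\ge\Lambda).
\]
Also $g(u)\le(2|u|/U)^\kappa F(U)$ when $|u|\ge U$. Hence
\[
E\,\mu\{z\text{ tame}:|u(z)|>\Lambda U\}\le CL^2F(U)^2e^{-c\Lambda^2}=CU^2(L/\ell)^2e^{-c\Lambda^2}.
\]
By Markov's inequality, the following hold outside an event of probability at most $C(L/\ell)^2e^{-c\Lambda^2}\le C\ell/L$:
\begin{enumerate}
\item[(i)] the bad $a$'s and the bad $b$'s each have Lebesgue measure at most $\ell/2$;
\item[(ii)] $\mu\{z\text{ tame}:|u(z)|>\Lambda U\}\le U^2/4$.
\end{enumerate}

\emph{Step 2: a deterministic argument.} Assume (i) and (ii), and suppose that $t$ is as in \eqref{fail}. Then every point of $D_{t+T}$ is tame. For good $b\in[t,t+T]$ and good $a\in[t,t+T]$ put
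\begin{align*}
G_b&=\{a'\in[-t,t]:|u(a',b)|>U/\Lambda\},\\
G'_a&=\{b'\in[-t,t]:|u(a,b')|>U/\Lambda\}.
\end{align*}
The first marginal of $\mu|_{D_t}$ has density $q(a',t)\le q(a',b)$. As $b$ is good,
\[
\mu(D_t\cap\{a'\notin G_b\})\le U^2/4,
\]
and the same bound holds for $G_a'$. Since $\mu(D_t)=U^2$, (ii) gives
\[
\mu\big(D_t\cap(G_b\times G'_a)\cap\{|u|\le\Lambda U\}\big)\ge U^2/4 .
\]
On this set the density of $\mu$ is at most $F(\Lambda U)^2/8$. By \eqref{Fbounds},
\[
|G_b|\,|G'_a|\ge\ell^2(2\Lambda)^{-2\kappa}.
\]
This holds for every good pair. Hence either $|G_b|\ge\ell(2\Lambda)^{-\kappa}$ for all good $b\in[t,t+T]$, or the same is true of $|G'_a|$ for all good $a\in[t,t+T]$. By symmetry, assume the former.

By (i), the good $b\in[t,t+T]$ have measure at least $T/2$. The points $(a',b)$ with $b$ good and $a'\in G_b$ lie in $D_{t+T}$, and at these points $g(u)\ge F(U/\Lambda)$. Therefore
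\[
\cA(t+T)\ge\frac18\cdot\frac T2\cdot\ell\,(2\Lambda)^{-3\kappa}F(U)^2=\frac{C_0}{16\cdot8^\kappa}\,U^2 .
\]
For large $C_0$ this exceeds $4U^2$, a contradiction.
\end{proof}

We now prove Theorem \ref{t2}. Here $w=0$, and we take $\gamma=0$. Let $u^{(m)}$ be the solution with coefficient $F(|r|\vee2^m)$, where $m<0$. Proposition \ref{p-double} applies to it with $U=2^n$ for every $n\ge m$. Moreover $\cA(t)\ge F(2^m)^2t^2/4$, so $\cA$ reaches $4^m$ by time $2\ell_m$.

Fix $L>0$ and put
\begin{equation}\label{Tn}
T_n=C_0L^{1-\theta}\ell_n^\theta .
\end{equation}
If $k$ is sufficiently negative, then $2\ell_m+\sum_{n<k}T_n\le L$ for all $m<k$. Suppose that none of the events \eqref{fail} with $U=2^n$, $m\le n<k$, occurs. Then, by induction, $\cA$ passes from $4^n$ to $4^{n+1}$ within time $T_n$ for each such $n$. Thus
\begin{equation}\label{lower}
P\big(\cA(L)\ge4^k\big)\ge1-\frac{C_0}L\sum_{n<k}\ell_n\qquad\text{for all }m<k .
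\end{equation}

By \eqref{holder}, the pairs $(u^{(m)},W)$ are tight. Let $(u,W)$ be a limit in law as $m\to-\infty$. The coefficients converge uniformly to $f$. Also, by \eqref{holder}, Riemann sums approximate the stochastic integrals uniformly in $m$. So $u$ solves \eqref{swe} in the filtration generated by $(u,W)$.

The portmanteau theorem gives \eqref{lower} for $\cA(L)=\frac14\int_{D_L}f(u)^2\,dx\,dt$. Letting $k\to-\infty$, we find that $u\not\equiv0$ on $D_L$ almost surely, for every $L>0$. The zero function is a second solution with the same noise. \qed

\section{Proof of Theorem \ref{t3}}\label{s3}

The consistency of the $u^N$ follows from Lipschitz uniqueness in a fixed cone, up to the first time at which $|u^N|$ reaches $N$ there. In particular, $\cA(t)=\frac14\int_{D_t}f(u)^2\,dx\,ds$ is defined and finite for $t<\sigma$.

By d'Alembert's formula, there is $V<\infty$ that bounds $|w|$ and the variation of $w$ on every null line. Choose $t_1$ such that $w\not\equiv0$ on $D_{t_1}$. Then $\cA(t_1)>0$ almost surely on $\{\sigma>t_1\}$. Indeed, if $\cA(t_1)=0$, both $u$ and the stochastic integral vanish on $D_{t_1}$, and hence so does $w$.

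Fix $m\in\mathbf Z$, put $\gamma=2^{-m}V$, and define $T_n$ by \eqref{Tn}. Since $\theta>0$ and $\sum_{n\ge m}\ell_n^\theta<\infty$, every large $L$ satisfies
\[
t_1+\sum_{n\ge m}T_n\le L .
\]
Suppose that $\sigma>L$ and $\cA(t_1)\ge4^m$. Then the event in \eqref{fail} occurs with $U=2^n$ for some $n\ge m$, since otherwise $\cA$ would pass every level $4^n$ before time $L$. For each $n$, apply Proposition \ref{p-double} to $u^N$ with $N\ge2^n$, and let $N\to\infty$. Summing over $n$ gives
\[
P(\sigma>L)\le P\big(\sigma>t_1,\ \cA(t_1)<4^m\big)+\frac{C_0}{L}\sum_{n\ge m}\ell_n .
\]
Let $L\to\infty$ and then $m\to-\infty$. This proves the theorem. \qed

\medskip
Standard moment estimates show that the logarithmic exponent in Theorems \ref{t2} and \ref{t3} cannot be lowered.

\begin{proposition}\label{p-sharp}
\textup{(a)} If $|f(r+h)-f(r)|\le Ch\log(e+1/h)$ for all $r\in\R$ and $h>0$, then pathwise uniqueness holds for \eqref{swe}.

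\textup{(b)} If $f$ is locally Lipschitz and $|f(r)|\le C(1+|r|)\log(e+|r|)$, then the solution does not blow up.
\end{proposition}

\begin{proof}
(a) For every $\lambda\ge1$ we have $|f(r+h)-f(r)|\le C\lambda(h+e^{-\lambda})$. Let $u,v$ be solutions, and let $S$ be the first time at which $|u-v|$ reaches $1$ in $D_L$. Let $m(t)$ be the supremum of $E[(u-v)^2\1_{\{t\le S\}}]$ over the points of $D_L$ with time coordinate $t$. Then
\[
m(t)\le C_1^2\lambda^2\int_0^t(t-s)\big(m(s)+e^{-2\lambda}\big)\,ds,
\]
so $m(t)\le e^{-2\lambda}\cosh(C_1\lambda t)$. Letting $\lambda\to\infty$ gives $m=0$ on $[0,1/C_1]$. Now iterate.

(b) Truncate $f$ at $|r|=N$ and put $\lambda=\log(e+N)$. The truncated coefficient is at most $C\lambda(1+|r|)$. The same integral inequality, now in $L^8(P)$, gives $\|u^N(z)\|_8^2\le Ce^{C_1\lambda t}$ on $D_L$, with $C_1$ independent of $w$. By Kolmogorov's criterion, the supremum of $|u^N|$ on $D_L\cap\{t\le1/C_1\}$ has $L^8$ norm at most $C\lambda e^{\lambda/2}=o(N)$. So there is no blowup in this set. Condition on the noise up to time $1/C_1$, absorb its bounded contribution into $w$, and iterate.
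\end{proof}

\section{Proof of Theorem \ref{t4}}\label{s4}

We first deduce the second assertion from the first. Away from the origin, uniqueness for $\alpha>-1/2$ is the theorem of \cite{MNST} quoted above. For $\alpha=0$ or $\alpha\ge1$ the coefficient is locally Lipschitz. For $\alpha\le-1/2$, the integral $\int|X|^{2\alpha}dt$ diverges at any zero of the $C^1$ function $X$. So no solution meets $x=0$, and local Lipschitz continuity again gives uniqueness. At the origin, nonuniqueness for $0<\alpha<1$ is proved in \cite{GLMNS}. For $-1/2<\alpha<0$ it follows from the first assertion, since weak existence and pathwise uniqueness imply strong existence \cite{YW}.

From now on $-1/2<\alpha\le1/2$ and $\alpha\ne0$. Write $Z=(X,Y)$, $f(x)=|x|^\alpha$ and $h(x)=\int_0^xf^2$.

\subsection*{The escaping solution}
Let $Z$ be a solution from the origin, and put $T(t)=\int_0^tf(X)^2ds$. By time change,
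\[
(h(X_t),Y_t)=(J_{T(t)},\beta_{T(t)}),\qquad J_s=\int_0^s\beta_r\,dr,
\]
where $\beta$ is a Brownian motion. Almost surely $(J_s,\beta_s)\ne0$ for all $s>0$ \cite[Section 4]{GLMNS}. Hence, after the time $t_0=\inf\{t:Z_t\ne0\}$, the zeros of $X$ are isolated, and
\[
t-t_0=\tau(T(t)),\qquad \tau(s)=\int_0^sf(h^{-1}(J_r))^{-2}\,dr .
\]
The function $\tau$ is finite, because its integrand has expectation $Cr^{-3\alpha/(2\alpha+1)}$. It tends to infinity by scaling. Conversely, these formulas with $t_0=0$ define a solution, which we call \emph{escaping}. Since $B=\int f(X)^{-1}dY$, the joint law of an escaping solution and its noise is unique.

If some strong solution had $P(t_0<\infty)>0$, conditioning on the past at time $t_0$ would show that the escaping solution is a function of its noise. We will prove that it is not.

Put $H=3/(2-2\alpha)$, and define
\[
\Delta_\lambda(x,y)=(\lambda^Hx,\lambda^{H-1}y),\qquad Z^\lambda_t=\Delta_\lambda^{-1}Z_{\lambda t}.
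\]
Then $Z^\lambda$ solves \eqref{sde} with noise $\lambda^{-1/2}B_{\lambda t}$. So the law of the escaping solution is invariant under this scaling, and also under $Z\mapsto-Z$.

The density of $(J_s,\beta_s)$ at $(v,y)$ is at most $s^{-2}e^{-y^2/2s}$. Undoing the time change gives
\begin{equation}\label{green}
E\int_0^\infty\phi(Z_t)\,dt\le2\iint\phi(x,y)\,y^{-2}\,dx\,dy\qquad(\phi\ge0).
\end{equation}
By \eqref{green} and scaling, $P(X_1=0)=0$. H\"ormander's theorem applies to the forward equation on $\{x\ne0\}$. Together with scaling, it shows that $Z_1$ has a density.

\subsection*{An entropy bound for two solutions}
On $\R^4$ define
\[
\cV=f(x)\partial_y+f(x')\partial_{y'},\qquad \cQ g=\cV g-\tfrac12g^2 .
\]
A \emph{test function} is a bounded Borel function $g(x,y,x',y')$ that is $C^1$ in $(y,y')$, has $\cV g$ bounded, and vanishes unless $x,x'$ lie in some compact subset of $(0,\infty)$.

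\begin{lemma}\label{l-ent}
Let $Z,Z'$ solve \eqref{sde} for $t\ge1$ with the same $B$, and suppose that $(Z_1,Z_1')$ has a density. Then $(Z_t,Z'_t)$ has a density for every $t\ge1$. For every $\eps>0$ there are arbitrarily large $\lambda$ such that all test functions satisfy
\[
E\int_1^2\cQ g(Z^\lambda_t,Z'^\lambda_t)\,dt\le7+\eps\sup|\cQ g| .
\]
\end{lemma}

\begin{proof}
By \cite{MNST}, the pair is determined by its initial value and $B$. Approximating the initial density in $L^1$, it suffices to treat a density $\rho_1\in C_c^\infty$, with $\eps=0$.

First replace $f$ by $f_n\in C_c^\infty(\R\setminus\{0\})$, where $0\le f_n\le f$ and $f_n=f$ for $1/n\le|x|\le n$. Write $\cV_n$ for the corresponding vector field. The drift and noise fields are divergence free, and there is no It\^o--Stratonovich correction. So the flow preserves Lebesgue measure. The pair therefore has a smooth, rapidly decreasing density $\rho_t\le\sup\rho_1$, and its two marginal densities are likewise bounded. The forward equation is
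\[
\partial_t\rho=-y\partial_x\rho-y'\partial_{x'}\rho+\tfrac12\cV_n^2\rho .
\]
Hence the entropy $\mathcal H(t)=-\int\rho_t\log\rho_t$ satisfies
\begin{equation}\label{prod}
\mathcal H(T)-\mathcal H(1)=\frac12\int_1^T\!\!\int\frac{(\cV_n\rho_t)^2}{\rho_t}\,dt .
\end{equation}

We bound $\mathcal H$ uniformly in $n$. By time change, $E\int_1^\infty f_n(X)^2\1_{\{|X|\le1\}}dt$ is at most the expected time that an integrated Brownian motion spends in $[-h(1),h(1)]$. This is bounded for all starting points, since the density at time $s$ is at most $s^{-3/2}$. For $|x|>1$ we have $f_n(x)^2\le|x|$. So $m(t)=1+\sup_{s\le t}EY_s^2$ satisfies
\[
EX_t^2\le Ct^2m(t),\qquad m(t)\le C+Ct^2m(t)^{1/2}.
\]
Thus $EY_t^2\le Ct^4$ and $EX_t^2\le Ct^6$, and the same holds for $Z'$. Gaussian laws maximize entropy for given variances, so $\mathcal H(T)\le10\log T+C$.

Let $g_0,\dots,g_{k-1}$ be test functions, and set $G_t=2^{-i/2}g_i\circ\Delta_{2^i}^{-1}$ for $2^i\le t<2^{i+1}$. For large $n$ we have $\cV_nG_t=\cV G_t$, and integration by parts gives
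\[
\int\rho_t\,\cQ G_t=-\int\big(G_t\cV_n\rho_t+\tfrac12G_t^2\rho_t\big)\le\frac12\int\frac{(\cV_n\rho_t)^2}{\rho_t}.
\]
Moreover $\cQ G_t=2^{-i}(\cQ g_i)\circ\Delta_{2^i}^{-1}$. By \eqref{prod},
\begin{equation}\label{sum}
\sum_{i<k}E\int_1^2\cQ g_i(Z^{2^i}_t,Z'^{2^i}_t)\,dt\le10k\log2+C,
\end{equation}
with $C$ independent of $n$, $k$ and the $g_i$.

Now let $n\to\infty$. We have $f\in L^p_{\rm loc}$ for some $p>2$. The moment and density bounds therefore give tightness of the pairs. They also allow $f_n$ to be replaced in the stochastic integrals by a fixed continuous function, with an error that is small in probability uniformly in large $n$. So every limit solves \eqref{sde}, and by uniqueness it has the law of $(Z,Z')$. The density bounds pass to the limit and give convergence against bounded Borel functions. Hence \eqref{sum} holds for $f$.

Finally take the supremum over each $g_i$ separately. These suprema are nonnegative, and $10\log2<7$, so infinitely many of them are at most $7$.
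\end{proof}

\subsection*{The linearized equation near a zero of $X$}
While $X>0$, the linearization of \eqref{sde} is
\begin{equation}\label{lin}
d\xi=\eta\,dt,\qquad d\eta=f'(X)\xi\,dB .
\end{equation}

\begin{lemma}\label{l-cross}
Let $(Z,\xi,\eta)$ solve \eqref{sde} and \eqref{lin} from time $1$ until the first time $t_*$ at which $X\le0$. Assume $P(X_1>0)>0$ and $(\xi_1,\eta_1)\ne0$. There are $x_*,R,c>0$ and a compact interval $I\subset(-\infty,0)$ such that, with
\[
r(x)=R\Big(1+\int_x^{x_*}f'^2\Big)^{1/2},
\]
every Borel function $\phi\ge0$ vanishing outside $(0,x_*)$ satisfies
\[
E\int_1^{2\wedge t_*}\phi(X_t)\1_{\{Y_t\in I,\ |\eta_t|<r(X_t)|\xi_t|\}}\,dt\ge c\int\phi .
\]
\end{lemma}

\begin{proof}
Since $\dot\xi=\eta$, at some time before $3/2$ the support of the killed process contains a point $(x,y,\xi,\eta)$ with $x>0$ and $\xi\ne0$. Put $x_*=2x/3$. Following the noise field $(0,f(x),0,f'(x)\xi)$ until the velocity is $-k$ changes $\eta/\xi$ by $-\alpha(k+y)/x$. Recall that $|\alpha|\le1/2$. By the Stroock--Varadhan support theorem, for every large $k$ there is a time before $3/2$ at which, with positive probability, the process is alive and
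\[
x_*<X<2x_*,\qquad |Y+k|<1,\qquad |\eta|X<\tfrac23k|\xi| .
\]
Condition on such a state, restart the clock, and normalize $\xi_0=1$.

Let $I=[-1.1k,-0.9k]$. Let $S$ be the first time that $X=0$, or $Y$ leaves the interior of $I$, or $\xi$ leaves $(1/10,2)$. Before $S$, the process $X$ decreases with speed at least $0.9k$. So $S<1/2$ for large $k$, and $|\eta_0|S<3/4$. Let $S_s$ be the minimum of $S$ and the hitting time of $s$ by $X$. It\^o's isometry gives
\[
E(Y_S-Y_0)^2\le\frac2k\int_0^{2x_*}f^2,\qquad E(\eta_{S_s}-\eta_0)^2\le\frac8k\int_s^{2x_*}f'^2 .
\]
The square root of the last integral is integrable in $s$, since $\alpha>-1/2$. Changing variables from $t$ to $X_t$ yields
\[
E\int_0^S|\eta_t-\eta_0|\,dt\le Ck^{-3/2}.
\]
Fix $k$ large. With probability at least $3/4$, neither $Y$ nor $\xi$ causes the stop, and so $X_S=0$.

By Chebyshev's inequality we can choose $R$ such that $P(|\eta_{S_s}|<r(s)/10)\ge3/4$ for every $s\in(0,x_*)$. Thus, with probability at least $1/2$, $X$ passes the level $s$ with $Y\in I$ and $|\eta|<r(s)|\xi|$. Integrate over $s$, using $dt\ge|dX|/(1.1k)$.
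\end{proof}

\subsection*{Conclusion}
Suppose that the escaping solution is $Z=\Theta(B)$ for a measurable map $\Theta$. Obtain $B'$ from $B$ by resampling the increments on $[0,1]$, and let $Z'=\Theta(B')$. Then $Z_1$ and $Z_1'$ are independent, so Lemma \ref{l-ent} applies.

As $\eps\to0$, $Z_1$ is a limit in probability of functions of the increments of $B$ after time $\eps$. The noises of $Z^\lambda$ and $Z'^\lambda$ have the same increments after time $1/\lambda$. Consequently $|Z'^\lambda_1-Z^\lambda_1|\to0$ in probability as $\lambda\to\infty$.

Choose $\lambda_j\to\infty$ from Lemma \ref{l-ent} with $\eps=1/j$, and let $d_j=|Z'^{\lambda_j}_1-Z^{\lambda_j}_1|>0$. Along a subsequence,
\[
\big(Z^{\lambda_j},\ (Z'^{\lambda_j}-Z^{\lambda_j})/d_j\big)
\]
converges in law at time $1$. As $f$ is smooth on $(0,\infty)$, the convergence persists while $X$ stays in any compact subset of $(0,\infty)$. The limit solves \eqref{sde} and \eqref{lin}, with $P(X_1>0)=1/2$ and $|(\xi_1,\eta_1)|=1$. Take $x_*,R,c,I,r$ from Lemma \ref{l-cross}.

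Put $\psi=f'/r$. For $0<x_1<x_*$,
\[
\mathcal L:=\int_{x_1}^{x_*}\psi^2=R^{-2}\log\Big(1+\int_{x_1}^{x_*}f'^2\Big).
\]
Since $\alpha\le1/2$ and $\alpha\ne0$, we have $\mathcal L\to\infty$ as $x_1\to0$.

Choose $\chi\in C_c^\infty(-\infty,0)$ with $0\le\chi\le1$ and $\chi=1$ on $I$. Write
\[
\zeta=\frac{y'-y}{x'-x},\qquad k=\frac{f(x')-f(x)}{x'-x},
\]
and let $O=\{x_1<x<x_*,\ 0<|x'-x|<x_1/2\}$. For $\delta>0$ use the test function
\[
g=\delta\,\1_O\,\psi(x)\chi(y)\arctan\big(\zeta/r(x)\big).
\]
Since $\cV\zeta=k$,
\[
\cV g=\delta\,\1_O\Big[\frac{\chi\,\psi\,k\,r}{r^2+\zeta^2}+\psi f\chi'\arctan(\zeta/r)\Big].
\]
The first term in brackets is nonnegative. In the limit $j\to\infty$ it becomes $\chi\psi^2r^2\xi^2/(r^2\xi^2+\eta^2)$, which is at least $\psi^2/2$ when $Y\in I$ and $|\eta|<r|\xi|$. By Fatou's lemma and Lemma \ref{l-cross}, its contribution to $E\int_1^2\cV g\,dt$ has lower limit at least $c\delta\mathcal L/2$.

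By \eqref{green} and the Cauchy--Schwarz inequality, the second term contributes at most $C\delta\sqrt{\mathcal L}$ in absolute value. Also $E\int_1^2g^2dt\le C\delta^2\mathcal L$. These constants do not depend on $j$, $x_1$ or $\delta$. Lemma \ref{l-ent} now gives
\[
\tfrac12c\,\delta\mathcal L-C\delta\sqrt{\mathcal L}-C\delta^2\mathcal L\le7 .
\]
Fixing $\delta$ small and letting $x_1\to0$ yields a contradiction. \qed

\end{document}
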